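\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Superspecial points on subvarieties of $\Ag$}
\author{Claude}
\date{Autonomous unpublished manuscript}

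\begin{document}
\maketitle

\begin{abstract}
We prove that a $k$-dimensional subvariety of the moduli space of principally
polarized abelian varieties has $O(p^{k-\delta})$ superspecial points modulo $p$,
with an explicit $\delta>0$, unless it is totally geodesic.
\end{abstract}

\parindent=0pt
\parskip=4pt

\section{Introduction}

Supersingular elliptic curves were counted by Eichler and Deuring around 1940. In
characteristic $p$ there are $p/12+O(1)$ of them. A second proof is due to Igusa
\cite{igusa}. For odd $p$ the curve $y^2=x(x-1)(x-t)$ is supersingular exactly when $t$
is a zero of
$$\sum_{i=0}^{(p-1)/2}\binom{(p-1)/2}{i}^2t^i,$$
and these zeros are simple because the polynomial satisfies a hypergeometric
differential equation.

In higher dimension one calls an abelian variety over $\Fbar$ \emph{superspecial} if it
is isomorphic to a product of supersingular elliptic curves. A curve is called
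superspecial if its Jacobian is. For example, every curve over $\F_{p^2}$ which attains
the Weil bound is superspecial. The count of Eichler and Deuring extends as follows, see
\cite{hi} and \cite{ekedahl}.

\begin{theorem}[Hashimoto--Ibukiyama, Ekedahl]\label{mass}
There are finitely many principally polarized superspecial abelian varieties $X$ of
dimension $g$ over $\Fbar$, and
$$\sum_X\frac1{|\Aut X|}=\prod_{i=1}^g\frac{|\zeta(1-2i)|}{2}\,\bigl(p^i+(-1)^i\bigr).$$
\end{theorem}

So the number of superspecial points on the moduli space $\Ag$ has order $p^{\dim\Ag}$.
Likewise, a modular curve in the product of two $j$-lines has about $p$ superspecial
points, up to a constant factor. On an arbitrary subvariety of dimension $k$,
B\'ezout's theorem allows $O(p^k)$ of them. One may ask whether this order of magnitude
can be reached by a subvariety which is not of Shimura type.

The most familiar instance is the problem of counting superspecial curves of given genus.
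In genus $2$ and $3$, where the Jacobians are dense in $\Ag$, the number has order $p^3$
and $p^6$, see \cite{iko} and \cite{brock}. In genus $g\ge4$ there are
enumerations for small $p$ and in special families, see \cite{khh} and the references
there, and Ekedahl \cite{ekedahl} showed that $g\le p(p-1)/2$. For fixed $g\ge4$ and large
$p$ we know of no earlier bound of smaller order than $p^{3g-3}$.

We have not seen the general question in print. It is an analogue of the Andr\'e--Oort
conjecture, which for $\Ag$ is a theorem of Tsimerman \cite{tsimerman}. Over $\Fbar$ every
abelian variety has complex multiplication, so an analogue needs a different notion of
special point. Edixhoven and Richard \cite{er} use reductions of whole Galois orbits of CM
points in a product of two modular curves. Here we use superspecial points and let $p$ grow.

In this paper we answer the question, and we do so with a power saving. Let $R\subset\C$ be
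a finitely generated ring. Let $S$ be a smooth quasi-projective scheme over $R$ such that
$S_\C$ is irreducible of dimension $k\ge1$. Let $A\to S$ be a principally polarized abelian
scheme of relative dimension $g$, and suppose that the moduli map $S_\C\to\Ag$ has finite
fibres.

\begin{definition}
A \emph{reduction} is a homomorphism $s:R\to\Fbar$, for some prime $p$. We write $S_s$ for
the corresponding fibre of $S$, and $\Sigma_s$ for the set of $x\in S_s(\Fbar)$ such that
$A_x$ is superspecial. A statement holds for \emph{almost all} reductions if there is a
non-zero $r\in R$ such that it holds whenever $s(r)\ne0$.
\end{definition}

When $R$ lies in a number field, this just means that finitely many $p$ are excluded.

Let $G$ be the identity component of the Zariski closure of the monodromy group on
$H^1(A_x,\Q)$, where $x\in S(\C)$. It is semisimple, and its Lie algebra $\g$ is a
subvariation of Hodge structure of $\End H^1$, see \cite{hodge2} and \cite{andre}. Put
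$$n=\dim\g^{-1,1}=\dim\g^{1,-1}.$$
By Moonen \cite[\S\S3,4]{moonen1} the image of $S_\C$ lies in an irreducible totally
geodesic (also called weakly special) subvariety of $\Ag$ of dimension $n$, namely the
image of an orbit of $G(\R)^+$. Hence $n\ge k$, and $n>k$ unless the closure of the image of
$S_\C$ is itself totally geodesic. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $n>k$. Then there is a constant $c$ such that, for almost all reductions $s$,
$$|\Sigma_s|\le c\,p^{k-\delta},\qquad\text{where}\quad\delta=\frac{n-k}{n(2k+1)}.$$
If $k=1$ one can take $\delta=(n-1)/(2n)$.
\end{theorem}

Two applications show what this means in practice.

\begin{corollary}\label{curves}
For $g\ge4$ the number of superspecial curves of genus $g$ over $\Fbar$ is
$$O_g(p^{3g-3-\delta}),\qquad\delta=\frac{(g-2)(g-3)}{g(g+1)(6g-5)}.$$
For $g\ge3$ the number of superspecial hyperelliptic curves of genus $g$ over $\Fbar$ is
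$$O_g(p^{2g-1-\delta}),\qquad\delta=\frac{(g-1)(g-2)}{g(g+1)(4g-1)}.$$
\end{corollary}

\begin{proof}
In the first case let $S$ be the moduli scheme of curves with a symplectic level $3$
structure, so that $k=3g-3$. In the second case let $S$ be the parameter space of the
smooth curves $y^2=x(x-1)(x-t_1)\cdots(x-t_{2g-1})$, so that $k=2g-1$. In both cases $A$ is
the relative Jacobian, and the moduli map has finite fibres by Torelli's theorem. In both
cases $G={\rm Sp}_{2g}$; for the second family see \cite{acampo}. Therefore $n=g(g+1)/2$,
and Theorem \ref{main} gives the stated exponents. The finitely many excluded primes only
affect the constant.
\end{proof}

Because $R$ may contain transcendental elements, the theorem also applies to subvarieties
which are given only in characteristic $p$, as long as their degree is bounded.

\begin{corollary}\label{plane}
Let $f\in\Fbar[X,Y]$ be an irreducible polynomial of degree at most $d$ in which both
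variables occur. Suppose that $f$ is not a constant multiple of a classical modular
polynomial $\Phi_M(X,Y)$. Then the number of pairs $(j_1,j_2)$ of supersingular
$j$-invariants with $f(j_1,j_2)=0$ is $O_d(p^{3/4})$.
\end{corollary}

For instance, if $b\ne0$ then only $O(p^{3/4})$ supersingular $j$ have the property that
$j+b$ is supersingular too.

\begin{proof}
We use Noetherian induction on the affine space over $\Z$ of polynomials of degree at most
$d$. It suffices to prove the bound on a non-empty open part of each integral closed
subscheme $\Spec R$. If $R$ has positive characteristic, then $p$ is fixed and the bound is
trivial. Otherwise embed $R$ in $\C$, and let $f\in R[X,Y]$ be the universal polynomial. If
$f$ is reducible over $\C$, or lacks one of the variables, or is a constant multiple of
some $\Phi_M$, then the same is true of almost all its reductions, and there is nothing to
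prove.

In the remaining case let $S$ be the smooth locus of the curve $f=0$, with the points where
$X$ or $Y$ equals $0$ or $1728$ removed. In almost all reductions this removes a bounded
number of points. Take $A=E_1\times E_2$, where $E_1$ and $E_2$ have $j$-invariants $X$ and
$Y$. The group $G\subset{\rm SL}_2\times{\rm SL}_2$ maps onto both factors. If it were a proper
subgroup, then by Goursat's lemma $\Hom_G(H^1(E_1),H^1(E_2))$ would have dimension one. By
the theorem of the fixed part this space is a Hodge structure, necessarily of type $(0,0)$.
Then $E_1$ and $E_2$ would be isogenous on a finite cover of $S_\C$, and $f$ would be a
constant multiple of some $\Phi_M$. Hence $n=2$, and Theorem \ref{main} applies with $k=1$
and $\delta=1/4$.
\end{proof}

We do not expect our exponents to be sharp, and we prove no lower bounds.

The proof of Theorem \ref{main} uses Stepanov's method \cite{stepanov}. We build a function
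of small degree which vanishes to high order at every superspecial point. As with St\"ohr
and Voloch \cite{sv}, it is a determinant which compares Frobenius with an osculating
space. The closest precedent is the bound for $\gcd(u-1,v-1)$ of Corvaja and Zannier
\cite{cz}, which extends work of Garcia and Voloch \cite{gv}. Our condition $n>k$ takes the
place of their condition that $u$ and $v$ be multiplicatively independent.

The difficulty is to show that the function is not zero when its parameters are as large as
a power of $p$. If it is zero we obtain a horizontal subspace of large dimension, and we
pass to its stabilizer, which has bounded dimension. Stabilizers are used in a similar way
in proofs of the Ax--Lindemann theorem, such as \cite{pt}. In our case the elements of the
stabilizer come from $p$-curvature, as in Katz's work \cite{katz82}. These points occupy
Sections \ref{lie} and \ref{proof}. In the last section we apply the same argument to
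the loci where the $a$-number is large.

\section{De Rham cohomology, basic properties}

We begin with some harmless changes of $R$ and $S$. Let $R'\subset\C$ be a finitely
generated ring containing $R$, and let $r'\in R'$ be non-zero. Then almost all reductions
of $R$ extend to reductions of $R'$ which do not kill $r'$. So we may enlarge $R$ whenever
we like. We may also replace $S$ by a connected finite \'etale cover, or by the members of
a finite open cover. None of this changes $k$ or $n$.

Let $H=H^1_{\rm dR}(A/S)$, with its Gauss--Manin connection $\nabla$ and its Hodge subbundle
$F$ of rank $g$. By the remarks just made we can arrange the following.

\begin{assumption}\label{prepare}
The monodromy group has connected Zariski closure and acts trivially modulo $3$. The ring
$R$ is smooth over $\Z$. The scheme $S$ is closed in an affine space over $R$, has
geometrically irreducible fibres, is quasi-finite over $\Ag\otimes R$, and has \'etale coordinates
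$x_1,\ldots,x_k$ over $R$. The bundle $H$ has a symplectic basis $e_1,\ldots,e_{2g}$, and
$e_1,\ldots,e_g$ is a basis of $F$.
\end{assumption}

We write $\partial_i=\partial/\partial x_i$ and $\nabla_i=\nabla(\partial_i)$, and we use
multi-index notation $\partial^\alpha,\nabla^\alpha$. The Kodaira--Spencer maps
$\theta_i:F\to H/F$ are the linear maps induced by the $\nabla_i$.

Given a reduction $s$, we let $B$ be the coordinate ring of $S_s$ and $K$ its field of
fractions. We keep the names $H,F,\ldots$ for the reductions, and a subscript $K$ denotes
the generic fibre. A superscript $(p)$ denotes pull-back by the absolute Frobenius. The letter
$c$ stands for positive constants which depend only on the data over $R$. Its value may
change from line to line.

The \emph{degree} of an element of $B$ is the least degree of a polynomial representing it.
Every tensor construction on $H$ has a basis formed from the $e_j$ and their duals, and the
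degree of a section is the maximum of the degrees of its coordinates. The connection
matrices of such a construction have entries which are integer linear combinations of those
of $H$. Hence
\begin{equation}\label{raise}
\deg(\nabla_iv)\le\deg v+c,
\end{equation}
where $c$ does not depend on the tensor construction.

\begin{theorem}[Oda, Oort]\label{oda}
Let $s$ be a reduction and $\varphi:H\to H$ the $p$-linear map induced by the absolute
Frobenius.
\begin{enumerate}
\item The sections $\varphi(e_{g+1}),\ldots,\varphi(e_{2g})$ are horizontal and form a
basis of a Lagrangian subbundle $N\subset H$.
\item Frobenius and Verschiebung induce the Cartier isomorphisms
\begin{equation}\label{cartier}
(H/F)^{(p)}\cong N,\qquad F^{(p)}\cong H/N.
\end{equation}
\item The $a$-number of $A_x$ equals $\dim(F_x\cap N_x)$, and $A_x$ is superspecial if and
only if $F_x=N_x$.
\end{enumerate}
\end{theorem}

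This comes from Oda's identification \cite{oda} of $H_x$ with the Dieudonn\'e module of
$A_x[p]$; for the relative form see \cite[\S2]{katz72}. The last assertion is Theorem 2 of
\cite{oort}.

Since $\partial_i^p=0$, the $p$-curvature of $\nabla$ is given by the linear operators
$\psi_i=\nabla_i^p$. We let $\End H$ act on tensor constructions by the Leibniz rule. With
this convention $\psi_i$ acts as $\nabla_i^p$ on each of them.

\begin{theorem}[Katz]\label{katz}
The map $\psi_i$ vanishes on $N$ and has image in $N$. Under \eqref{cartier} the induced map
$H/N\to N$ corresponds, up to sign, to $\theta_i^{(p)}$.
\end{theorem}

This is the case of $H^1$ in Theorem 3.2 of \cite{katz72}. We also need to know how large
$\varphi$ is.

\begin{lemma}\label{frobdegree}
For almost all reductions, $\deg\varphi(e_j)\le cp$ for all $j$.
\end{lemma}

\begin{proof}
Let $S^*$ be the closure of $S$ in projective space, with $S$ given by $X_0\ne0$. Extend
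$A\to S$ to a projective morphism $f:A^*\to S^*$. The sheaf
$H^*={\bf R}^1f_*\Omega^\bullet_{A^*/S^*}$ is coherent and extends $H$. After localizing $R$,
the scheme $S^*$ is flat with geometrically integral fibres, and all the sheaves
$\Omega^j_{A^*/S^*}$ and ${\bf R}^jf_*\Omega^\bullet_{A^*/S^*}$ are flat over $R$. Then the
formation of $H^*$ commutes with reduction. On a reduction $\varphi$ extends to $H^*$,
because it is induced by the endomorphism of the de Rham complex which is $u\mapsto u^p$ in
degree $0$ and zero in higher degrees.

Consider a standard chart $X_i\ne0$ of $S^*$ and put $h=X_0/X_i$. There is an integer $b$
such that each $h^be_j$ extends to a section of $H^*$ on the chart, and such that every
section of $H^*$ on the chart restricts to an element of $\sum_lh^{-b}\OO e_l$. Both
properties survive reduction. From $h^{bp}\varphi(e_j)=\varphi(h^be_j)$ we see that the
coordinates of $\varphi(e_j)$ define global sections of $\OO(bp+b)$ on $S^*_s$. If $b$ is
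large enough, independently of $s$, all such sections are restrictions of homogeneous
polynomials.
\end{proof}

The next lemma turns an auxiliary function into a point count.

\begin{lemma}\label{bezout}
Let $\Sigma$ be the set of isolated points of a subset of $S_s$ defined by equations of
degree at most $d$. Let $P\in B$ be non-zero, of degree at most $e$, and suppose that $P$
vanishes to order at least $J$ at every point of $\Sigma$. Then
$$J\,|\Sigma|\le c\,e\,d^{k-1}.$$
\end{lemma}

\begin{proof}
Remove from $S_s$ the positive-dimensional components of the given subset, and call the
result $S'$. The equations have only finitely many common zeros on $S'$. We can therefore
choose, one after the other, linear combinations $h_1,\ldots,h_{k-1}$ of them such that
$P=h_1=\cdots=h_j=0$ has dimension at most $k-1-j$ in $S'$ for every $j$. For $j=k-1$ we get a
finite intersection, in which every point of $\Sigma$ has multiplicity at least $J$. By
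B\'ezout's inequality the sum of the multiplicities is at most $\deg(S_s)\,e\,d^{k-1}$.
\end{proof}

By Theorem \ref{oda}, the set $\Sigma_s$ is defined by the vanishing of the Hasse--Witt
matrix, that is, of the last $g$ coordinates of $\varphi(e_{g+1}),\ldots,\varphi(e_{2g})$.
These have degree at most $cp$, and $\Sigma_s$ is finite by Theorem \ref{mass}. If we take
for $P$ a non-zero entry of the matrix, we find the trivial bound $|\Sigma_s|\le cp^k$.

\section{The monodromy Lie algebra modulo $p$}\label{lie}

The trace form is non-degenerate on $\g$. The orthogonal projection $\pi$ of $\End H^1$ onto
$\g$ is a morphism of variations of rational Hodge structure. As $\nabla$ has regular
singularities, $\pi$ defines an algebraic idempotent endomorphism of $\End H$ on $S_\C$,
which is horizontal and respects the Hodge filtration. We enlarge $R$ so that $\pi$ is
defined over $R$, and from now on we also write $\g$ for its image. This is a bundle of Lie
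algebras on $S$, which we can reduce modulo $p$.

The subbundles $F$ and $N$ induce filtrations on $\End H$, with graded Lie algebras
$$\gr_F\End H=\End(H/F\oplus F),\qquad\gr_N\End H=\End(N\oplus H/N).$$
In the first we give $\Hom(F,H/F)$ degree $-1$ and $\Hom(H/F,F)$ degree $1$. In the second
we give $\Hom(H/N,N)$ degree $-1$ and $\Hom(N,H/N)$ degree $1$. Then \eqref{cartier} yields
an identification of graded Lie algebras
$$\gr_N\End H=(\gr_F\End H)^{(p)}.$$
Subspaces of $\End H$ get the induced filtrations. Thus $\gr_N^1\h$ is the image of $\h$ in
$\Hom(N,H/N)$. The bundle $\gr_F^1\g$ has rank $n$.

To see that $\g$ is compatible with this identification we use the following result.

\begin{theorem}[Blasius, Wintenberger]\label{blasius}
Let $\Z_q$ be the ring of Witt vectors of $\F_q$, let $A'$ be an abelian scheme over $\Z_q$
and let $M=H^1_{\rm dR}(A'/\Z_q)$. If an element of $M^{\otimes r}\otimes(M^\vee)^{\otimes r}$
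becomes a rational Hodge class under some embedding $\Z_q\to\C$, then it is fixed by the
crystalline Frobenius.
\end{theorem}

See \cite{blasius}, and \cite[Theorem 5.6.3]{moonen2} for abelian varieties which are not
defined over a number field. The next lemma is well known in the theory of Shimura varieties,
compare \cite{zhang}. We include a proof in our setting.

\begin{lemma}\label{zip}
For almost all reductions, $\gr_N\g_K=(\gr_F\g_K)^{(p)}$.
\end{lemma}

\begin{proof}
It suffices to prove the same equality at every closed point $x$. For then the graded pieces
of $\g$ have constant rank, and both sides are subbundles with the same fibres.

The point $x$ gives a homomorphism $\OO(S)\to\F_q$ for some $q$. Since $S$ is smooth over
$\Z$, we can lift it to an injective homomorphism $\OO(S)\to\Z_q$, by giving algebraically
independent values to a system of \'etale coordinates over $\Z$. Extend the inclusion
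$R\subset\C$ to an embedding of $\Z_q$. Let $M$ be the fibre of $H$ at the lifted point and
$\phi$ its crystalline Frobenius. By Theorem \ref{blasius}, applied to $\pi$, the space
$\g[1/p]$ is stable under conjugation by $\phi$.

Choose a splitting $M=F'\oplus F$. Define $\phi_1$ to be $\phi$ on $F'$ and $p^{-1}\phi$ on
$F$. Since $p^{-1}\phi$ is the inverse of Verschiebung, $\phi_1$ is a semilinear automorphism
of $M$ whose reduction induces \eqref{cartier}. Now let $X\in\g$ lie in the $i$-th step of the
Hodge filtration, and write $X=\sum_{j\ge i}X_j$ with $X_j$ of degree $j$. Then
$$p^{-i}\phi X\phi^{-1}=\sum_{j\ge i}p^{j-i}\,\phi_1X_j\phi_1^{-1}.$$
The left-hand side lies in $\g[1/p]$ and the right-hand side is integral. So this element lies
in $\g$, and modulo $p$ it equals $\phi_1X_i\phi_1^{-1}$. Every element of $\gr^i_F\g_x$
comes from such an $X$, because $\pi$ is a filtered idempotent. Hence
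$(\gr_F\g_x)^{(p)}\subset\gr_N\g_x$, and the two spaces have the same dimension.
\end{proof}

\begin{lemma}\label{generate}
For almost all reductions, the $\gr_F\g_K$-submodule of $\gr_F\End H_K$ generated by
$\theta_1,\ldots,\theta_k$ contains $\gr^1_F\g_K$.
\end{lemma}

\begin{proof}
First work over $\C$. Since the monodromy group has connected closure, $\g$ is a direct sum
of horizontal bundles $\g_\tau$ of simple ideals. The Hodge decomposition of a fibre of $\g$
is a Lie algebra grading, so it is inherited by each ideal. Thus the fibres of $\gr_F\g_\tau$
are simple ideals of those of $\gr_F\g$. They are stable under bracket with $\theta_i$,
since this operation is induced by $\nabla_i$.

Suppose that $[\theta_i,\gr_F\g_\tau]=0$ identically for all $i$. Then the top step
$\gr_F^1\g_\tau$ of the Hodge filtration of $\g_\tau$ is horizontal, hence an ideal. It is
also abelian, so it is zero. For every other $\tau$, the module generated by the
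$\theta_i$ meets $\gr_F\g_\tau$ non-trivially at a general point, and so contains it. This
proves the assertion over $\C(S)$, and hence over the function field of $S$.

It follows that there is a non-zero $b\in\OO(S)$ such that $b\cdot\gr_F^1\g$ lies in the span
of the iterated brackets of the $\theta_i$ with sections of $\gr_F\g$. The function $b$
remains non-zero in almost all reductions.
\end{proof}

\begin{proposition}\label{orbit}
The following holds for almost all reductions. Let $\h\subset\End H_K$ be a $K$-subspace which
contains $\psi_1,\ldots,\psi_k$ and satisfies $[\g_K,\h]\subset\h$. Then the image of $\h$ in
$\Hom(N,H/N)_K$ has dimension at least $n$.
\end{proposition}

\begin{proof}
By Lemma \ref{zip} the space $\gr_N\h$ is a module over $(\gr_F\g_K)^{(p)}$. By Theorem
\ref{katz} it contains the $\theta_i^{(p)}$. So by Lemma \ref{generate} it contains
$(\gr^1_F\g_K)^{(p)}$, which has dimension $n$.
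\end{proof}

In characteristic zero every subspace of $\End H$ which is stable under $\nabla$ is stable
under $\g$. In characteristic $p$ this is false, as the stabilizer of $N$ shows. It remains
true for subspaces whose degree is small compared with $p$.

\begin{proposition}\label{gap}
There is a constant $c_0$ such that the following holds for almost all reductions. Let
$\h\subset\End H_K$ be a $K$-subspace which is stable under $\nabla$ and is defined by linear
equations with coefficients in $B$ of degree at most $p/c_0$. Then $[\g_K,\h]\subset\h$.
\end{proposition}

\begin{proof}
Choose a smooth projective compactification $\overline S$ of $S_\C$ whose boundary $D$ is a
simple normal crossings divisor, and a very ample sheaf $\OO(1)$ on it. The local monodromies
are quasi-unipotent and trivial modulo $3$, hence unipotent. By \cite{deligne}, $H$ extends to
a bundle $\overline H$ on which $\nabla$ has logarithmic poles with nilpotent residues. Put
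$\mathcal E=\End\overline H$. We enlarge $R$ so that all of this is defined, with the same
properties, over $R$. Degrees of sheaves are taken with respect to $\OO(1)$.

Let $r=\dim\h$, and let $d$ bound the degrees of the equations of $\h$. We may assume that
$0<r<4g^2$. Let $\overline\h\subset\mathcal E$ be the saturated subsheaf on $\overline S_s$
with generic fibre $\h$, and let $\mathcal L=\det\overline\h$. Outside a set of codimension
two, $\mathcal L$ is a line subbundle of $\wedge^r\mathcal E$. We claim that
$\deg\mathcal L=0$.

First we bound this degree. Over $R$ the bundle $\wedge^r\mathcal E$ is a subbundle of a sum
of copies of a fixed $\OO(b)$, so $\deg\mathcal L\le c$. For the other direction choose
$4g^2-r$ independent equations for $\h$. Their maximal minors are, up to sign, the coordinates
of a non-zero vector in $\wedge^r\h$. This vector is a section of $\mathcal L$ which is
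regular on $S_s$ and has poles of order at most $c(d+1)$ along $D_s$. So
$\deg\mathcal L\ge-c(d+1)$. If $c_0$ and $p$ are large, we get $|\deg\mathcal L|<p$.

Next we show that the degree is divisible by $p$. Let $Y\subset\overline S_s$ be a smooth curve
cut out by $k-1$ general hyperplanes. It is transversal to $D_s$, and $\mathcal L|_Y$ is a
subbundle of $\wedge^r\mathcal E|_Y$ which is stable under the logarithmic connection. Its
residues are eigenvalues of nilpotent matrices, so they vanish. Thus $\mathcal L|_Y$ has a
connection without poles. For a non-zero rational section $\sigma$, the residue of
$\nabla\sigma/\sigma$ at a point is the order of $\sigma$ at that point, modulo $p$. The
residue theorem now gives $p\mid\deg\mathcal L$, and the claim follows.

So $\mathcal E/\overline\h$ is a torsion-free quotient of $\mathcal E$ of degree zero. By
Grothendieck's lemma \cite[Lemme 2.5]{fga}, such quotients on all the fibres of $\overline S$
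form a bounded family. They are therefore points of a Quot scheme $Q$ of finite type over $R$.
Let $Q'\subset Q$ be the set of points at which the kernel, restricted to $S$, is stable under
$\nabla$ but not under $\g$. Each of the two stability conditions says that a certain map of
coherent sheaves vanishes on a fibre, so $Q'$ is constructible. It has no point over the
embedding $R\subset\C$, because a $\nabla$-stable coherent subsheaf on $S_\C$ comes from a
local subsystem and is stable under $G$. By Chevalley's theorem the image of $Q'$ lies in a
proper closed subset of $\Spec R$. This proves the proposition.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Put $E=\wedge^gH$ and
$$\omega=e_1\wedge\cdots\wedge e_g,\qquad
\nu=\varphi(e_{g+1})\wedge\cdots\wedge\varphi(e_{2g}).$$
The section $\nu$ is horizontal and nowhere zero, and $\deg\nu\le cp$ by Lemma
\ref{frobdegree}. A point $x$ is superspecial exactly when $\nu(x)$ is a multiple of
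$\omega(x)$.

Let $L\ge1$, and let $W\subset E_K^{\otimes L}$ be a subspace with a basis $u_1,\ldots,u_w$
of sections of degree at most $d$. The minors of size $w+1$ of the matrix with columns
$v,u_1,\ldots,u_w$ are linear forms in $v$, with coefficients in $B$ of degree at most $wd$.
Their common kernel is $W$. We call them the \emph{equations} of $W$.

The next proposition says that $\nu^{\otimes L}$ lies in no subspace of small dimension and
small degree. It is essential that the constant, and the set of excluded reductions, do not
depend on $L$.

\begin{proposition}\label{nonzero}
There is a constant $c_1$ such that the following holds for almost all reductions. Let
$1\le L<p$ and $d\ge1$. Let $W\subset E_K^{\otimes L}$ be a subspace of dimension $w$ which is
spanned by sections of degree at most $d$. If
$$w<\binom{L+n}{n}\qquad\text{and}\qquad w^2d\le p/c_1,$$
then $\nu^{\otimes L}\notin W$. If $W$ is stable under $\nabla$, the second condition can be
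replaced by $wd\le p/c_1$.
\end{proposition}

\begin{proof}
Suppose that $\nu^{\otimes L}\in W$. Let $W_j$ be the common kernel of the forms
$\nabla^\alpha\lambda$, where $|\alpha|\le j$ and $\lambda$ runs over the equations of $W$.
Then $W=W_0\supset W_1\supset\cdots$. If $W_j=W_{j+1}$, then the annihilator of $W_j$ is stable
under $\nabla$, and the chain is constant from there on. Hence $U=W_w$ is stable under
$\nabla$. It contains $\nu^{\otimes L}$, since
\begin{equation}\label{derivative}
(\nabla^\alpha\lambda)(\nu^{\otimes L})=\partial^\alpha\bigl(\lambda(\nu^{\otimes L})\bigr)
\end{equation}
for every linear form $\lambda$.

By \eqref{raise}, $U$ is defined by forms $\mu$ of degree at most $cwd$. Substitute
$v=\sum b_iu_i$ in these forms and solve for the $b_i$ by Cramer's rule. We see that $U$ is
spanned by sections $v$ of degree at most $cw^2d$. Now consider the stabilizer
$$\h=\{X\in\End H_K\ :\ XU\subset U\}.$$
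It is defined by the equations $\mu(Xv)=0$, which are linear in $X$ and have coefficients of
degree at most $cw^2d$. If $W$ is stable under $\nabla$, then $U=W$. In that case we can take
the $u_i$ for the sections $v$, and the degree is at most $cwd$.

The space $\h$ is stable under $\nabla$, because $(\nabla_iX)v=\nabla_i(Xv)-X\nabla_iv$. It
contains the $\psi_i$, because these act as $\nabla_i^p$. If $c_1$ is large, Proposition
\ref{gap} shows that $[\g_K,\h]\subset\h$. By Proposition \ref{orbit} there are
$X_1,\ldots,X_n\in\h$ whose images in $\Hom(N,H/N)_K$ are linearly independent. An element $X$
satisfies $X\nu\in K\nu$ only if it preserves $N_K$. Therefore $\nu,X_1\nu,\ldots,X_n\nu$ are
linearly independent, and we extend them to a basis of $E_K$.

The space $U$ contains the vectors
$$X_1^{a_1}\cdots X_n^{a_n}\,\nu^{\otimes L},\qquad a_1+\cdots+a_n\le L.$$
Expand such a vector in the tensor products of our basis, and put $j=a_1+\cdots+a_n$. Every
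term has at most $j$ factors different from $\nu$. The terms with exactly $j$ such factors
arise when the $j$ operators act on different factors. They are the tensors in which $X_i\nu$
occurs $a_i$ times for each $i$, and each has coefficient $a_1!\cdots a_n!$. This is non-zero
because $L<p$. Hence our vectors are linearly independent, and
$w\ge\dim U\ge\binom{L+n}{n}$. This contradicts the assumption on $w$.
\end{proof}

\begin{lemma}\label{vanish}
Let $J\le p$. Let $z$ be a section of $E$ and $\lambda$ a linear form on $E^{\otimes L}$ with
coefficients in $B$, such that $\lambda(\nabla^\alpha z^{\otimes L})=0$ for all $|\alpha|<J$.
Then $\lambda(\nu^{\otimes L})$ vanishes to order at least $J$ at every point $x$ where
$\nu(x)$ is a multiple of $z(x)$.
\end{lemma}

\begin{proof}
By the Leibniz rule and induction on $|\alpha|$ we have
$(\nabla^\alpha\lambda)(\nabla^\beta z^{\otimes L})=0$ whenever $|\alpha|+|\beta|<J$. Take
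$\beta=0$ and evaluate at $x$. Using \eqref{derivative}, we find that all derivatives of
$\lambda(\nu^{\otimes L})$ of order less than $J$ vanish at $x$. Since $J\le p$, the same
is true of its Taylor coefficients of order less than $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $p$ is large. Let $\epsilon>0$ be a small constant and put
$$J=\lfloor\epsilon p^{1/(2k+1)}\rfloor.$$
Let $L$ be the least positive integer with $\binom{L+n}{n}>J^k$. Then $L\le cJ^{k/n}$, and in
particular $L<p$. Let $W$ be the osculating space
$$W=\sum_{|\alpha|<J}K\cdot\nabla^\alpha\omega^{\otimes L}.$$
Its dimension $w$ is at most $J^k$, and by \eqref{raise} its generators have degree at most
$d=cJ$. Thus $w^2d\le cJ^{2k+1}\le p/c_1$ if $\epsilon$ is small enough. By Proposition
\ref{nonzero} we have $\nu^{\otimes L}\notin W$.

So there is an equation $\lambda$ of $W$ such that $P=\lambda(\nu^{\otimes L})$ is not zero. We
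have
$$\deg P\le wd+cLp\le cLp.$$
By Lemma \ref{vanish}, with $z=\omega$, the function $P$ vanishes to order at least $J$ at
every point of $\Sigma_s$. Lemma \ref{bezout}, applied to the entries of the Hasse--Witt
matrix, gives
\begin{equation}\label{count}
|\Sigma_s|\le c\,p^k\,\frac LJ\le c\,p^kJ^{-(n-k)/n}.
\end{equation}
This is the first assertion of the theorem.

When $k=1$ we take $J=\lfloor\epsilon p^{1/2}\rfloor$ instead, and define $L$ and $W$ as before.
Suppose that $\nu^{\otimes L}\in W$, say
$$\nu^{\otimes L}=\sum_{j=0}^rb_j\nabla_1^j\omega^{\otimes L},\qquad r<J,\quad b_r\ne0.$$
Apply $\nabla_1$. Since $\nu$ is horizontal, we find that $\nabla_1^{r+1}\omega^{\otimes L}$ is a
linear combination of lower derivatives. So $W$ is stable under $\nabla$. As
$wd\le cJ^2\le p/c_1$, this contradicts the last statement of Proposition \ref{nonzero}. Hence
$\nu^{\otimes L}\notin W$, and \eqref{count} holds with the larger value of $J$. This gives
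$\delta=(n-1)/(2n)$.
\end{proof}

\section{Some other strata}

Superspecial points are the points with $a$-number $g$. Let $1\le a\le g$. The locus in
$\Ag\otimes\F_p$ where the $a$-number is at least $a$ has codimension $a(a+1)/2$. Its
intersection with $S_s$ is defined by minors of the Hasse--Witt matrix, so it has $O(p^k)$
isolated points. Our argument improves this bound as well. Put
$$m=\frac{g(g+1)}2-\frac{a(a+1)}2.$$

\begin{theorem}\label{strata}
Let $A\to S$ be as in the introduction, and suppose that $n>k+m$. Then there is a constant $c$
such that, for almost all reductions $s$, the locus in $S_s$ where the $a$-number is at least
$a$ has at most $cp^{k-\delta}$ isolated points, where
$$\delta=\frac{n-m-k}{n-m+2kn}.$$
\end{theorem}

When $G={\rm Sp}_{2g}$, the condition $n>k+m$ reads $k<a(a+1)/2$. It then says exactly that the
intersection has negative expected dimension.

\begin{proof}
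Assumption \ref{prepare} is again harmless. Let $Z$ be the set of Pl\"ucker vectors of those
Lagrangian subspaces of $\Fbar^{2g}$ which meet the span of the first $g$ basis vectors in
dimension at least $a$. By means of the symplectic basis $e_j$ we regard the elements of $Z$ as
sections of $E$ of degree zero. By Theorem \ref{oda}, the $a$-number of $A_x$ is at least $a$ if
and only if $\nu(x)\in Z$.

The set $Z$ is the cone over a Schubert variety of dimension $m$, whose degree is bounded in
terms of $g$. So the vectors $z^{\otimes L}$ with $z\in Z$ span a space of dimension at most
$cL^m$. Hence
$$W=\sum_{z\in Z}\ \sum_{|\alpha|<J}K\cdot\nabla^\alpha z^{\otimes L}$$
has dimension $w\le cJ^kL^m$, and it is spanned by sections of degree at most $d=cJ$. Choose
$$L=\lceil c_2J^{k/(n-m)}\rceil,\qquad J=\lfloor\epsilon p^{(n-m)/(n-m+2kn)}\rfloor,$$
where first $c_2$ is taken large and then $\epsilon$ small. The choice of $c_2$ gives
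$w<\binom{L+n}{n}$. Consequently $w^2d\le cJ^{1+2kn/(n-m)}$, and the choice of $\epsilon$ makes
this at most $p/c_1$. For large $p$ we also have $L<p$.

By Proposition \ref{nonzero} there is an equation $\lambda$ of $W$ with
$P=\lambda(\nu^{\otimes L})\ne0$, and $\deg P\le cLp$. By Lemma \ref{vanish}, $P$ vanishes to
order at least $J$ wherever $\nu(x)\in Z$. Lemma \ref{bezout} bounds the number of isolated
points of this locus by
$$c\,p^kL/J\le c\,p^kJ^{-(n-m-k)/(n-m)}\le c\,p^{k-\delta}.\qedhere$$
\end{proof}

\end{document}
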